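\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\bA}{\mathbb A}\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\tB}{\widetilde B}\newcommand{\tW}{\widetilde W}

\begin{document}
\title[Semistable alterations over quasi-excellent rings]
{Semistable alterations over quasi-excellent rings of mixed characteristic}
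\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Alteration, semistable reduction, quasi-excellent ring,
ideal-adic completion, Bertini theorem}

\begin{abstract}
We construct global regular alterations, with strictly semistable
reduction, over every quasi-excellent algebra over a $p$-adic discrete
valuation ring whose residue fields satisfy a finiteness condition of
Epp's type. The dimension is arbitrary. By Gabber's lifting theorem,
this applies to all rings obtained from $\mathbb Z_p$ by extensions of
finite type, localizations and ideal-adic completions.
\end{abstract}
\maketitle

\section{Introduction}

In this paper $O$ is a henselian discrete valuation ring of
characteristic $0$, with uniformizer $\pi$ and perfect residue field
$\kappa$ of characteristic $p>0$. An \emph{extension} of $O$ is its
integral closure in a finite extension of its fraction field. For a
field $k$ of characteristic $p$, put $k^{p^\infty}=\bigcap_nk^{p^n}$.
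Consider the following condition on an $O$-algebra.
\begin{itemize}
\item[(E)] If $k$ is the residue field of a maximal ideal containing
$p$, then $[k:k^p]$ and $[k^{p^\infty}:\kappa]$ are finite.
\end{itemize}
It holds, for instance, if these fields are finitely generated over
$\kappa$. Our goal is the following theorem (see \S\ref{proof}).

\begin{maintheorem}\label{MT1}
Let $A$ be a quasi-excellent $O$-algebra satisfying (E). Let $X$ be an
integral separated $A$-scheme of finite type, flat over $O$. Then there
are an extension $O'$ of $O$, a regular integral $O'$-scheme $X'$, and
a projective alteration $X'\to X$ over $O$, such that the special fiber
of $X'$ over $O'$ is a reduced divisor with strict normal crossings.
\end{maintheorem}

Grothendieck asked whether quasi-excellent schemes can be
desingularized \cite[(7.9.6)]{EGA}. De Jong \cite{dJ96,dJ97} constructed
regular alterations for schemes of finite type over an excellent base of
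dimension at most two, and semistable ones over a complete discrete
valuation ring. The bound on the base was raised to three in
\cite{CP,Te17}. Over a general base one has Gabber's weak local
uniformization \cite{ILO}, which provides regular schemes that are not
proper over $X$. This is the substitute for a regular alteration used by
Kurano--Shimomoto \cite{KS} and, recently, in \cite{MMRS}. Hartl's
semistable models of smooth rigid spaces \cite{Ha} are likewise local.
Condition (E) comes from Epp's theorem \cite{Epp}, which is essentially
the case where $X$ is the spectrum of a discrete valuation ring. We do
not remove (E), and we control neither the degree of the alteration nor
horizontal divisors.

Together with the main theorem of \cite{KS}, we obtain a lifting theorem
for alterations (see Appendix~\ref{app}).

\begin{maintheorem}\label{MT2}
Let $A$ be a Noetherian $O$-algebra, complete for an ideal $I$. If $A/I$
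is quasi-excellent and satisfies (E), then the conclusion of Main
Theorem~\ref{MT1} holds over $A$. It holds over every ring built from
$O$ by finitely many extensions of finite type, localizations and
ideal-adic completions, such as
$O\langle x_1,\dots,x_n\rangle[[t_1,\dots,t_m]]$.
\end{maintheorem}

The paper is organized as follows.

In \S\ref{notation}, we fix terminology and state the results we quote.

In \S\ref{sard}, we refine de Jong's fibration method to obtain
alterations, of finite type over $O$, whose special fibers satisfy a
form of Sard's theorem. We borrow Poonen's use of $p$-th powers
\cite{Po} and Temkin's use of Pank's theorem \cite{Te17}.

In \S\ref{bertini}, we deduce a Bertini theorem from a dimension bound
modeled on Beilinson's bound for singular supports \cite{Be}.

In \S\ref{tube}, we show that a tubular neighborhood of a singular fiber
comes from a blow-up of a rational variety. The computation is in the
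spirit of Elkik's approximation theorem \cite{El}.

In \S\ref{proof}, we pull back an alteration of this blow-up and cut it
down. As in Temkin's localization argument \cite{Te08}, we treat one
generic point of the bad locus at a time.

\section{Notation and conventions}\label{notation}

Schemes are Noetherian. We write $V_\kappa$ for the special fiber over
the current extension of $O$. Relative dimension means the dimension of
the generic fiber.

Let $V$ be an $F$-finite scheme of characteristic $p$. The sheaf
$\Omega_V$ of absolute differentials is coherent. Put
$\Omega_V(v)=\Omega_V\otimes k(v)$ and $\delta(v)=\log_p[k(v):k(v)^p]$.
In a finitely generated field extension, $\delta$ increases by the
transcendence degree. Under specialization, it drops by the codimension
\cite{Ku}. The sequence
\[
0\to\fm_v/\fm_v^2\to\Omega_V(v)\to\Omega_{k(v)}\to0
\]
is exact, and its last term has dimension $\delta(v)$. A set \emph{has
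$\delta\le a$} if all its points do.

\begin{lemma}\label{fields}
Let $A$ be quasi-excellent and satisfy {\rm(E)}. Then $A/\pi A$ is
$F$-finite, and both conditions of {\rm(E)} hold at every point of
characteristic $p$ of every $A$-scheme of finite type.
\end{lemma}

\begin{proof}
Both conditions pass to finitely generated field extensions. Let
$x\ni\pi$ be a prime strictly contained in a maximal ideal $\fm$. The
field $k(x)$ has a discrete valuation whose residue field is finitely
generated over $A/\fm$. This valuation is trivial on $k(x)^{p^\infty}$,
which is therefore finite over $\kappa$. A quasi-excellent local ring of
characteristic $p$ with $F$-finite residue field is $F$-finite
\cite{Ku}, so $k(x)$ is $F$-finite. As $A$ is a Nagata ring, $A/\pi A$
is $F$-finite.
\end{proof}

A \emph{marking} of a flat $O$-scheme $V$ is a family of effective
Cartier divisors $D_1,\dots,D_l$ with sum $V_\kappa$. For
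$J\ne\emptyset$, put
\[
V_J=\bigcap_{i\in J}D_i,\qquad
V_J^\circ=V_J\setminus\bigcup_{i\notin J}D_i .
\]
We call $V$ \emph{semistable at} $v\in V_J^\circ$ if it is regular at
$v$ and equations of the $D_i$, $i\in J$, are part of a regular system
of parameters.

Suppose that $A$ is a universally catenary domain as in
Lemma~\ref{fields}, that $V$ is of finite type over $A$, and that each
component of $V$ dominates $\Spec A$ with relative dimension $\nu$. Put
$D(x)=\Ht x+\delta(x)$. For $v\in V_J^\circ$ over $x$, the dimension
formula reads $\dim\cO_{V,v}+\delta(v)=D(x)+\nu$. Hence
\begin{equation}\label{criterion}
\dim\Omega_{V_J}(v)\ge D(x)+\nu-|J|,
\end{equation}
with equality if and only if $V$ is semistable at $v$.

A \emph{toroidal scheme} is an integral scheme of finite type over an
extension of $O$, with reduced special fiber, which is log smooth for a
given \emph{boundary} divisor containing the special fiber. Its
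\emph{strata} are the logarithmic strata in the special fiber. A Cartier
divisor supported in the boundary meets the special fiber in a union of
strata.

We use flattening by blow-ups \cite{RG} and the following theorems.
\begin{itemize}
\item[(T1)] An integral quasi-excellent $\mathbb Q$-scheme has a regular
blow-up with center in its singular locus \cite[Theorem 1.1]{Te08}.
\item[(T2)] Let $C\supset O$ be a discrete valuation ring dominating
$O$, whose residue field $k$ has $k^{p^\infty}$ algebraic over $\kappa$.
For every sufficiently large extension $O'$, the normalization of
$C\otimes_OO'$ has ramification index one over $O'$
(\cite{Epp}, \cite[Tag 09F9]{St}).
\item[(T3)] A henselian valued field has a purely wild algebraic
extension whose composite with the maximal tame extension is
algebraically closed (\cite{KPR}; see \cite[\S2.4]{Te17}). The residue
extension of a purely wild extension is purely inseparable.
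\item[(T4)] Let $T\to B$ be a projective morphism to an integral
excellent scheme, with geometrically reduced generic fiber. There are a
projective alteration $B_2\to B$ and a finite morphism
$T_2\to T\times_BB_2$, an isomorphism on generic fibers, such that
$T_2\to B_2$ is flat with geometrically reduced fibers
(\cite[Theorem 2.1$'$]{BLR}, \cite[\S3]{Te10}).
\item[(T5)] A flat relative curve with a flat marking and semistable
generic fiber has a projective semistable modification after a normal
alteration of the base. This modification is an isomorphism over the
semistable locus \cite[1.1, 1.3, 1.5]{Te10}.
\item[(T6)] A connected semistable marked curve over a toroidal scheme,
smooth off the boundary, is toroidal \cite[Expos\'e VI]{ILO}. Extending
$O$ preserves toroidal schemes and their strata. After a suitable
extension, a toroidal scheme has a strictly semistable log blow-up
(\cite{KKMS}, applied after a barycentric subdivision; see \cite{Sa}).
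\end{itemize}
For both the curves and the log blow-ups of (T6), each new stratum is
smooth over an old one. For curves, this is read from the local
equations $xy=\text{monomial}$. For log blow-ups, the maps of strata are
locally split surjections of tori.

In \S\S\ref{sard}--\ref{tube}, the field $\kappa$ is algebraically
closed.

\section{Alterations with a Sard property}\label{sard}

\begin{definition}
A morphism $\Sigma\to S$ of finite type is \emph{smoothly covered} if
each fiber $\Sigma_s$ is the image of a smooth $k(s)$-scheme of finite
type.
\end{definition}

This property is stable under base change, finite unions, and
precomposition with smooth morphisms. Moreover:
\begin{equation}\label{qf}
\parbox{0.85\textwidth}{if $\Sigma\to S$ is smoothly covered and factors
through a quasi-finite $S$-scheme $S'$, then $\Sigma\to S'$ is smoothly
covered.}
\end{equation}
Indeed, a connected smooth $k(s)$-scheme over $S'_s$ maps to one point
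$s'$. The extension $k(s')/k(s)$ is then separable, so the scheme is
smooth over $k(s')$.

This section is devoted to the following theorem.

\begin{theorem}\label{algebraic}
Let $T\to\bP^c_O$ be a projective surjection of relative dimension $n$,
with $T$ integral. There are an extension $O_1$, positive weights on
$\tB=\bA^{c+1}$, and weighted homogeneous polynomials
$\rho=(\rho_0,\dots,\rho_c)$ over $O_1$, of equal degree and with
algebraically independent reductions, with the following property.

Every extension of $O_1$ lies in an extension over which there exist a
projective alteration $B'\to\t,B$ and a morphism $B'\to\bP^c$ extending
$\rho$, together with an integral strictly semistable scheme $Y$,
projective of relative dimension $n$ over $B'$, and a generically finite
$B'$-morphism $Y\to T\times_{\bP^c}B'$. Marking $Y$ by the components of
$Y_\kappa$, we have:
\begin{enumerate}
\item $B'\to\tB$ is finite \'etale over the generic point of
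$\tB_\kappa$;
\item each $Y_K\to\tB$ is smoothly covered;
\item each $Y_K\to T'$ is smoothly covered, where $T'$ is the Stein
factorization of $Y\to T\times_{\bP^c}B'$.
\end{enumerate}
\end{theorem}

In the lemmas below, a \emph{model} is an integral flat projective
$O$-scheme. A morphism from a toroidal scheme to a model is
\emph{adapted} to a closed subset if it is dominant and the preimage of
that subset lies in the boundary.

\begin{lemma}\label{curve}
Let $C^*\to C\to S$ be morphisms of models, and let $\Delta\subset C$ be
a Cartier divisor finite over $S$. Assume that $C^\circ=C\setminus\Delta$
is smooth of relative dimension one over $S$, and that $C^*\to C$ is an
isomorphism over $C^\circ$. Then there are a projective alteration
$S_1\to S$ and a closed subset $Z_1\subsetneq S_1$ with the following
property.

Each toroidal $Y\to S_1$ adapted to $Z_1$ carries a toroidal semistable
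curve $Y'$, with a projective morphism $Y'\to C^*\times_SY$ that is an
open immersion over $C^\circ\times_SY$. The boundary of $Y'$ is the
union of the preimages of $\Delta$ and of the boundary of $Y$.
\end{lemma}

\begin{proof}
Choose a normal $S_1$, and normalize the closure of
$C^\circ\times_SS_1$ in $C^*\times_SS_1$. Its generic fiber is smooth,
since the characteristic is $0$. Mark it by the closure of the points of
the generic fiber above $\Delta$. Enlarging $S_1$, flatten the curve and
the marking and apply (T5). None of this changes the part over
$C^\circ$. Choose $Z_1$ so that, away from it, the resulting curve is
smooth and its marking is the reduced preimage of $\Delta$. Pull back to
$Y$, take a component, and use (T6).
\end{proof}

\begin{lemma}\label{projection}
Let $T\to B$ be a flat morphism of models with geometrically reduced
fibers of dimension $n\ge1$. Let $Z\subset T$ be closed and contain no
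component of a fiber. There are a blow-up $C\to T$ with center finite
over $B$, a $B$-morphism $C\to S=\bP^{n-1}_B$, and a Cartier divisor
$\Delta\subset C$ finite over $S$, such that $C\setminus\Delta\to S$ is
smooth of relative dimension one, and $\Delta$ contains the exceptional
divisor and the preimage of $Z$.
\end{lemma}

\begin{proof}
Embed $T$ in a projective space, and work first over $\kappa$. Vanishing
on a variety of positive dimension imposes at least $a+1$ conditions on
forms of degree $a$. Comparing with the dimension of the base gives:
\begin{itemize}
\item[($\dagger$)] In a projective family, let $\theta_i$ be forms of
equal degree that do not all vanish on any positive-dimensional component
of a geometric fiber. For general $g_i$ of large degree, the form
$\sum g_i\theta_i$ vanishes on no such component.
\end{itemize}
Forms of degree divisible by $p$ have well-defined differentials. Choose
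general $H_1,\dots,H_n$ of large degree divisible by $p$. Then the
relative form $dH_1\wedge\dots\wedge dH_n$ vanishes on no component of a
fiber, since first jets can be prescribed at more than $\dim B$ smooth
points of any component. By ($\dagger$), there is a form $\theta$ which
vanishes on $Z$, on the non-smooth locus and on the zeros of this
$n$-form, but on no component of a fiber. Put $F_j=\theta^pH_j+G_j^p$,
with $\deg\theta$ large and $G_j$ general. The $dF_j=\theta^pdH_j$ are
independent off $V(\theta)$.

Fix a geometric point $(b,\lambda)$ of $B_\kappa\times\bP^{n-1}$, say
with $\lambda_1\ne0$. The $G_j$ for which $\lambda_1F_j-\lambda_jF_1$
vanishes on a given positive-dimensional variety form a set of
codimension greater than $\deg G_j$. Apply this successively for
$j=2,\dots,n$. For general $(G_j)$, these $n-1$ equations cut out a
finite subset of $V(\theta)_b$ for every $(b,\lambda)$. In the same way,
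$V(F_1,\dots,F_n)_b$ is finite for every $b$.

Lift the $F_j$ to $O$, and let $C$ be the blow-up of the ideal they
generate. Let $\Delta_1$ be the union of the exceptional divisor, the
preimage of $Z$, and the non-smooth locus of $C\to S$. It is finite over
$S$, because this holds on the special fiber and everything is proper
over $O$. Apply ($\dagger$) to $C_\kappa\to S_\kappa$ and to equations
of $\Delta_1$, and lift the coefficients $g_i$. This gives $\Delta$.
\end{proof}

\begin{lemma}\label{relative}
Let $T\to B$ be a surjection of models, of relative dimension $n$. Let
$T^*\to T$ be a projective alteration and $Z^*\subsetneq T^*$ a closed
subset. There are a projective alteration $B_1\to B$ and a closed subset
$Z\subsetneq B_1$ with the following property.

For each toroidal $B'\to B_1$ adapted to $Z$, there are a toroidal $Y$,
projective of relative dimension $n$ over $B'$, and a generically finite
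$B'$-morphism $Y\to T^*\times_BB'$, such that $Y\to T^*$ is adapted to
$Z^*$. Each stratum of $Y$ is smooth over a stratum of $B'$, and is
smoothly covered over the Stein factorization of $Y\to T\times_BB'$.
\end{lemma}

\begin{proof}
If $n=0$, take $B_1=T^*$, $Z=Z^*$ and $Y=B'$. Let $n\ge1$.

We may alter $B$, and we may replace $T$ by a finite cover, which does
not change the Stein factorization. So we may assume that $T^*\to T$ is
birational and, by (T4), that $T\to B$ is flat with geometrically reduced
fibers and $B$ is normal. We also flatten $T^*$ and the components of
$Z^*$ that dominate $B$. The other components of $Z^*$ are handled by
enlarging $Z$. By Zariski's main theorem, $T^*\to T$ is now an
isomorphism over the generic points of all fibers.

Apply Lemma~\ref{projection} to the union of the image of $Z^*$ and the
locus over which $T^*\to T$ is not an isomorphism. Apply
Lemma~\ref{curve}, with $C^*$ the closure of $C^\circ$ in
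$C\times_TT^*$. Finally, apply the induction hypothesis to
$S_1\to S\to B$ and $Z_1$. We obtain $Y_0\to B'$ and a curve $Y\to Y_0$.
Only the last assertion needs proof.

Let $S'$ be the Stein factorization of $Y_0\to S\times_BB'$. Over
$C^\circ$, each stratum of $Y$ is open in the base change of a stratum of
$Y_0$. It is thus smoothly covered over $C^\circ\times_SS'$, and
\eqref{qf} applies.

The preimages of $\Delta$ and of the exceptional divisor are unions of
strata. A stratum over $\Delta$, away from the exceptional divisor, is
smoothly covered over $S'$. Since $\Delta\to S$ is finite, \eqref{qf}
applies again. A stratum over the exceptional divisor is smoothly covered
over $B'$. Since the center of the blow-up is finite over $B$,
\eqref{qf} applies once more.
\end{proof}

The \emph{Gauss point} of $\bP^c_O$ is the generic point of its special
fiber.

\begin{lemma}\label{gauss}
Let $B_1\to\bP^c_O$ be an alteration. After extending $O$, there are
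forms $R_0,\dots,R_c$ of equal degree, with algebraically independent
reductions, such that the pull-back of the function field of $B_1$ by
$R:\bP^c\dashrightarrow\bP^c$ is unramified at the Gauss point.
\end{lemma}

\begin{proof}
Let $b=(b_1,\dots,b_c)$ be affine coordinates, and let $K$ be the
completed function field at the Gauss point. Adjoin to $K$ an algebraic
closure of the fraction field of $O$. The value group becomes divisible,
so tame extensions are unramified. Apply (T3) and descend to a finite
level. After extending $O$, we get a finite extension $\widetilde K/K$,
with purely inseparable residue extension, over which a Galois closure of
the function field of $B_1$ becomes unramified. By (T2), we may assume
that $\pi$ is a uniformizer of $\widetilde K$.

By lifting purely inseparable extensions, enlarge $\widetilde K$ until
its residue field is $\kappa(b^{1/q})$ for a power $q$ of $p$, keeping
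$\pi$ a uniformizer. Then $\widetilde K$ is the completed function field
at the Gauss point for coordinates $b'$ lifting $b^{1/q}$. Approximate
$b_j\in\widetilde K$ by rational functions $R_j(b')/R_0(b')$. By
Krasner's lemma, any close enough approximation works.
\end{proof}

\begin{lemma}\label{absolute}
Let $B_1\to\bP^c_O$ be a projective alteration and $Z\subsetneq B_1$ a
closed subset. After extending $O$, there are $\tB$ and $\rho$ as in
Theorem~\ref{algebraic}, a toroidal projective alteration $B'\to\tB$, and
a morphism $B'\to B_1$ adapted to $Z$, such that:
\begin{enumerate}
\item $\rho=u\cdot(x_0,\dots,x_c)$ on $B'$, where the $x_i$ are the
coordinates of $\bP^c$, and $u$ is a section of $\cO(-1)$ invertible off
the boundary;
\item the strata of $B'$ are smoothly covered over $\tB$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c=0$, extend $O$ and take $B'=\tB=\bA^1$, with boundary $V(\pi u)$.

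Let $c\ge1$. Take $R$ from Lemma~\ref{gauss}. Replace $B_1$ by a normal
projective model of a component of the pull-back, dominating both $B_1$
and the source of $R$, and add $V(R_0)$ to $Z$. A solution $\rho'$ of the
new problem gives the solution $R(\rho')$ of the old one.

We may thus assume that $B_1$ is finite \'etale off a hypersurface
$\Delta$ flat over $O$, and that $Z$ lies over $\Delta\cup\bP^c_\kappa$.
Choose coordinates so that the section $o=(0:\dots:0:1)$ misses $\Delta$.
The blow-up $Q$ of $o$ is a $\bP^1$-bundle over $S=\bP^{c-1}$. Apply
Lemma~\ref{curve} to the normalization $C$ of $Q$ in the function field
of $B_1$, with $C^*$ dominating $B_1$. Apply the induction hypothesis to
$(S_1,Z_1)$. We get $B''\to\tB''$, $\rho''$, $u''$, and a toroidal curve
$Y\to Q\times_SB''$ that is \'etale off $\Delta$.

Put $\tB=\tB''\times\bA^1$, with last coordinate $t$ of weight
$\deg\rho''$, and put $\rho=(\rho'',t)$. Let $M$ be the blow-up of
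$B''\times\bA^1$ along $(u'',t)$. It is a semistable curve over $B''$,
smooth off the boundary. The morphism $M\to Q\times_SB''$ defined by
$\rho$ is an isomorphism away from $o$. Let $B'$ be a component of the
pull-back of $Y$ to $M$. It agrees with $Y$ away from $o$, and it is
\'etale over $M$ away from $\Delta$. So it is toroidal, and (1) holds.

The divisor $\widehat\Delta=\{\Delta(\rho)=0\}\subset\tB$ is finite over
$\tB''$, as its equation is monic in $t$. Its preimage in $B'$ is
supported in the boundary. The strata above it are smoothly covered over
$\tB''$, hence over $\widehat\Delta$ by \eqref{qf}. Away from
$\widehat\Delta$, the morphism $B'\to B''\times\bA^1$ is \'etale and
respects strata. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
Apply Lemma~\ref{relative} with $T^*=T$, and then Lemma~\ref{absolute}.
Use (T6) to make $Y$ strictly semistable. Each $Y_K$ is a union of
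strata, so (2) and (3) follow. The scheme $B'_\kappa$ is reduced and
smoothly covered over $\tB_\kappa$. Its finite generic fiber is therefore
\'etale, which gives (1).
\end{proof}

\section{A Bertini theorem for $F$-finite schemes}\label{bertini}

In this section, schemes are $F$-finite $\kappa$-schemes. Let $V\to G$ be
of finite type, and let $g\in G$. Regard $\Omega_G(g)$ as an affine space
over $k(g)$. Let $\Lambda_g$ be the constructible cone of covectors whose
pull-back vanishes at some geometric point of $V$ over $g$.

\begin{definition}
The morphism $V\to G$ is \emph{Sard at $g$} if $\Lambda_g$ has
codimension at least $\delta(g)$.
\end{definition}

If $d\sigma_1,\dots,d\sigma_N$ generate $\Omega_G$, this says that the
constructible set
\begin{equation}\label{Lambda}
\{(g,\xi)\in G\times\bA^N\mid\xi\cdot d\sigma\in\Lambda_g\}
\end{equation}
has $\delta\le N$ over $g$. The condition is unchanged if $G$ is replaced
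by a closed subscheme through which $V$ factors.

Consider functions $F_j=F_j^0+\sum_it_{ji}H_{ji}$ on $G$, for
$1\le j\le c$, with $t_{ji}\in\kappa$. We say that $F$ \emph{moves along}
$G_0\subset G$ if, for each $j$ and each $g\in G_0$, the pairs
$(H_{ji},dH_{ji})$ span $k(g)\oplus\Omega_G(g)$. A tuple $t$ is
\emph{general} if each entry avoids a finite set depending on the earlier
entries.

\begin{theorem}\label{Bertini}
Let $G_0\subset G$ be constructible. Assume that $V$ is regular over
$G_0$, that $V\to G$ is Sard at its points, and that $F$ moves along
$G_0$. Let $Y$ be a smooth $\kappa$-scheme of finite type, and let
$b:Y\to\bA^c$ be everywhere Sard. Define $V'\subset V\times Y$ by the
equations $F_j=b_j$. For general $t$, the following hold over $G_0$.
\begin{enumerate}
\item These $c$ equations have independent differentials along $V'$.
\item Fix functions $\sigma_1,\dots,\sigma_N$ on $G$. The set of
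$(g,\xi)$ such that $\xi\cdot d\sigma$ vanishes at a point of $V'$ over
$g$, but not at its image in $V$, has $\delta\le N$.
\item The set of $g$ over which $dF_1,\dots,dF_c$ are dependent at some
point of $V$ has $\delta\le c-1$.
\end{enumerate}
\end{theorem}

If $Y$ is the origin, then $V'$ is the zero locus of $F$. In that case
the $F_j$ may be sections of line bundles in (1) and (2), since we can
work on finitely many trivializing open sets. By (2) and \eqref{Lambda},
the passage from $V$ to $V'$ preserves the Sard property over $G$, and
over any base of $G$.

\begin{lemma}\label{slice}
If a constructible subset of $G\times\bA^M$ has $\delta\le a+M$, then its
slice at a general $t\in\kappa^M$ has $\delta\le a$. In particular, if
for each $j$ the $H_{ji}$ have no common zero, then a general $F$ has no
zero on a given constructible set with $\delta<c$.
\end{lemma}

\begin{proof}
A general hyperplane $t_1=\text{constant}$ contains no generic point of
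the set, so it lowers $\delta$. Repeat this $M$ times. For the second
assertion, take the universal zero locus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bertini}]
For a constructible $\Gamma\subset\bA^c\times(\bA^c\setminus0)$, put
\[
\Xi=\{(g,\lambda,\xi)\in G_0\times\bA^c\times\bA^N\mid
(F(g),\lambda)\in\Gamma,\ \lambda\cdot dF+\xi\cdot d\sigma\in\Lambda_g\}.
\]
First let $t\in\bA^M$ vary. For fixed $g$ and $\lambda\ne0$, the affine
map $t\mapsto(F(g),\lambda\cdot dF)$ onto $\bA^c\times\Omega_G(g)$ is
surjective. So the fiber of the universal $\Xi$ over $g$ has dimension at
most $\dim\Gamma+N+M-c-\delta(g)$. By Lemma~\ref{slice}, for general $t$,
\[
\Xi\ \text{ has }\ \delta\le\dim\Gamma-c+N .
\]
Take for $\Gamma$ the set \eqref{Lambda} of $Y\to\bA^c$, with the zero
section removed. Then $\dim\Gamma\le c$. A relation
$\xi\cdot d\sigma=\lambda\cdot(db-dF)$ on $V\times Y$, with $\lambda\ne0$,
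at a point of $V'$, gives a point of $\Xi$. This proves (2). For $N=0$,
the set $\Xi$ has $\delta\le0$ and is stable under scaling $\lambda$. It
is therefore empty, which is (1). For (3), take $N=0$ and
$\Gamma=\bA^c\times(\bA^c\setminus0)$, and use scaling again.
\end{proof}

We shall verify the Sard property as follows.

\begin{lemma}\label{test}
\begin{enumerate}
\item A smoothly covered morphism $V\to G$ is Sard. Lifts of a $p$-basis
of $k(g)$ have independent differentials at all points of $V$ over $g$.
\item Let $V\to G$ be proper, with $V$ regular over $g$. If $\delta(g)$
elements of $\Omega_G(g)$ are independent at all points over $g$, then
$V\to G$ is Sard at $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\Omega_{k(g)}$ injects into the differentials at each point of a
smooth $k(g)$-scheme. Thus $\Lambda_g$ lies in the kernel of
$\Omega_G(g)\to\Omega_{k(g)}$. In (2), $\Omega_V$ is locally free along
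the proper fiber, so the cone $\Lambda_g$ is closed. It meets a subspace
of dimension $\delta(g)$ only in $0$.
\end{proof}

\section{Algebraization of tubular neighborhoods}\label{tube}

Let $A\supset O$ be an excellent domain satisfying (E). Let $W$ be an
integral marked projective $A$-scheme, dominating $\Spec A$ with relative
dimension $\nu$. Fix a point $z\in V(\pi)$ with prime ideal $\fp$. Put
\[
R=A_\fp,\quad\fm=\fp R,\quad k=R/\fm,\quad r=\delta(z),\quad
d=\Ht\fp+\nu-1 .
\]
For an $A$-scheme $V$, write $V_{[N]}=V\otimes_AR/\fm^N$. We assume:
\begin{itemize}
\item[(A1)] $W[1/p]$ is regular, and $W$ is semistable over every proper
generalization of $z$ in $V(\pi)$.
\item[(A2)] There are $s_1,\dots,s_r\in A$, lifting a $p$-basis of $k$,
whose differentials are independent on each $W_J^\circ$ at all points
over these generalizations.
\end{itemize}
By Cohen's theory, there is a complete discrete valuation ring
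$C\subset\widehat R$ containing $O$ and the $s_i$, with uniformizer $\pi$
and residue field $k$. Thus $W_{[N]}$ is a projective $C$-scheme.

Let $\mathcal M$ be the coherent sheaf of continuous logarithmic
differentials of $\widehat W=W\otimes_A\widehat R$ over $C$. Locally,
choose equations $d_i$ of the $D_i$ with product $\pi$. Then $\mathcal M$
is obtained from the continuous differentials by adjoining symbols
$\ell_i$, subject to $dd_i=d_i\ell_i$ and $\sum\ell_i=0$.

\begin{lemma}\label{jacobian}
The $d$-th Fitting ideal of $\mathcal M$ contains a power of $\fm$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be its zero locus. Let $w\in\widehat W_J^\circ$ not lie over
$\fm$. Absolute differentials of $F$-finite rings commute with
completion. So (A1), (A2) and \eqref{criterion} give
\[
\dim\mathcal M(w)=(D(z)+\nu-|J|-r)+(|J|-1)=d .
\]
Here $D$ is constant on the generalizations of $z$ in $V(\pi)$, because
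$R$ is catenary. Hence the image of $\Sigma$ in $\Spec\widehat R$ meets
$V(\pi)$ only in the closed point, and is finite over $C$.

A closed point $w$ of $\Sigma[1/p]$ would have residue field finite over
$C[1/p]$. Then $\mathcal M(w)$ would be a quotient of $\fm_w/\fm_w^2$.
But $\widehat W$ is regular at $w$ by (A1) and excellence, of dimension
at most $d$. So $\Sigma[1/p]$ is empty.
\end{proof}

Let $\fa\subset\cO_W$ be an ideal, containing a power of $\fp$, that
generates this Fitting ideal. Put $\fb=\fa\fp^3$, and let $\tW$ be the
blow-up of $\fb$. Fix $N$ with $\fm^{N-1}\subset\fb^2$ on $W\otimes R$.
Choose a line bundle $L$ such that, for $0\le i<l$, the bundle
$L_i=L(-D_1-\dots-D_i)$ is very ample and $L_i\otimes\fb\cO_{\tW}$ is
ample on $\tW$. We identify $L_l=\pi L$ with $L_0$.

Let $H_0,\dots,H_{l-1}$ be the tautological ample bundles of the factors
of $(\bP^n_O)^l$, and put $H_l=H_0$. Let $P\to(\bP^n)^l$ be the affine
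scheme of homomorphisms $d_i:H_i\to H_{i-1}$ with $d_1\cdots d_l=\pi$. It
is semistable for the marking given by the $d_i$, and its relative
dimension over $O$ is $m=nl+l-1$. Fix an integral projective closure
$\overline P$ over $(\bP^n)^l$.

Choose $n+1$ sections of each $L_i$, generating it over $z$. We call them
the $i$-th \emph{block}. They define $\phi:W\to P$ near the fiber over
$z$. Let $E^0\to\tW$ be the total space of
$\bigoplus_i(L_i\otimes\fb\cO_{\tW})^{n+1}$, of rank $m+1$, with
tautological sections $\tau$. The sections $\psi=\phi+\tau$ define
$\psi:E^0\to P$ near the fiber over $z$.

\begin{theorem}\label{tubular}
Let $e\ge1$. For suitable $n\ge e$ and $\phi$, there are a point
$b=(1:b_1:\dots:b_c)\in\bP^c(C)$, where the $b_j$ have algebraically
independent residues over $\kappa$, and a blow-up
$T\to\overline P\times\bP^c$, with the following properties.
\begin{enumerate}
\item The center lies in the locus where $\pi$ and the last $e$
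coordinates of the first block vanish.
\item Let $E\to E^0$ be flat and of finite type. Every morphism
$E\to P\times\bP^c$, defined near the fiber over $z$ and equal to
$(\psi,b)$ on $E_{[N]}$, lifts to $T$ near that fiber. On $E_{[2]}$, the
lift is induced by a fixed morphism
$E^0_{[2]}\to T_C=T\times_{\bP^c}\Spec C$.
\item The sheaf $\Omega_{E^0_{[2]}/T_C}$ is locally generated by $d+1$
elements.
\end{enumerate}
\end{theorem}

\begin{proof}
Include in the first block a very ample system and its products with
generators of $\fp$. Then $\phi:W_{[N]}\to P_C$ is a closed immersion.
For $\fq\in\{\fm,\fa,\fa\fb\}$, let $\fq^\natural\subset\cO_{P_C}$ be the
ideal of the scheme-theoretic image of $V(\fq)\subset E^0_{[N]}$ under
$\psi$.

\smallskip\noindent
{\bf Step 1.} We study these three ideals.

Work in a chart $\bA^{nl}\times\{d_1\cdots d_l=\pi\}$ of $P_C$, with its
standard basis $\partial_1,\dots,\partial_m$ of logarithmic derivations.
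Let $\omega$ be a local generator of $\fb\cO_{\tW}$. Trivialize $L_i$ by
the section $\phi_{i0}$ that defines the chart. Modulo $\omega^2$,
passing from $\phi$ to $\psi$ adds $\omega(\tau_{ij}-X_{ij}\tau_{i0})$ to
an affine coordinate $X_{ij}$, and multiplies $d_i$ by
$1+\omega(\tau_{i0}-\tau_{i-1,0})$. Hence there are linear fiber
coordinates $\tau'_0,\dots,\tau'_m$ on $E^0$ such that
\begin{equation}\label{taylor}
\psi^*f\equiv\phi^*f+\omega\sum_{j=1}^m\tau'_j\,\phi^*(\partial_jf)
\pmod{\omega^2}.
\end{equation}
Let $\fq$ be $\fm$ or $\fa$. If $\phi^*f\in\fq$, then $f\in\fq^\natural$
and $\psi^*f\equiv\phi^*f$ modulo $\fm^2\fq$. So $\psi^*\fq^\natural$
generates $\fq$. The same holds for $\fq=\fa\fb$, because
$(\fa^\natural)^2(\fm^\natural)^3\subset(\fa\fb)^\natural$.

Fix a point $\epsilon\in E^0$ over $z$. If $f,f'\in\fq^\natural$ and
$\psi^*f'$ generates $\fq$ at $\epsilon$, we call $\psi^*f/\psi^*f'$ a
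\emph{ratio}. It is computed from arbitrary lifts to
$\cO_{E^0,\epsilon}$, and it is well defined modulo $\fm^2$ by the choice
of $N$. Let $\Pi\subset\Omega_{E^0_{[2]}/C}(\epsilon)$ be spanned by the
differentials of the ratios and of the functions $\psi^*f$. We claim that
$\Pi$ has codimension at most $d+1$.

Put $\mu=m-d$. By Nakayama's lemma, $\fa$ is generated by the
$\mu\times\mu$ minors of $(\phi^*\partial_jf)$, where $f$ runs over the
ideal of $W_{[N]}$. After renumbering, one such minor
$\Delta=\det(\phi^*\partial_jf_i)_{i,j\le\mu}$ generates $\fa$ at
$\epsilon$. Let $x\in\fp$ generate $\fm$ there, and take
$\omega=\Delta x^3$. The local ring of $\tW$ is a localization of
$\cO_W[\fp/x,\fa/\Delta]$. Modulo $\fm^2$, these generators are ratios or
functions $\psi^*f$. So $\Pi$ contains all differentials coming from
$\tW$.

For $i\le\mu$, let $g_i$ be the determinant obtained from
$(\partial_jf_h)_{h,j\le\mu}$ by replacing the $i$-th column with
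$(f_1,\dots,f_\mu)$. By \eqref{taylor},
\[
\psi^*g_i\equiv\omega\Bigl(\Delta\tau'_i+\sum_{j>\mu}\Delta_{ij}\tau'_j\Bigr)
\pmod{\omega^2},
\]
where the $\Delta_{ij}$ are minors. This holds at every point of
$E^0_{[N]}$ over the chart, so $g_i\in(\fa\fb)^\natural$. Therefore
$\tau'_i+\sum_{j>\mu}(\Delta_{ij}/\Delta)\tau'_j$ is a ratio modulo
$\fm^2$. The quotient by $\Pi$ is thus spanned by
$d\tau'_0,d\tau'_{\mu+1},\dots,d\tau'_m$, which proves the claim.

\smallskip\noindent
{\bf Step 2.} We descend the ideals to a rational base.

Every finite subset of $C/\pi^N$ comes from a discrete valuation ring
$C_0\subset C$ that is finite \'etale over the completion $C_b$ of some
$O[b_1,\dots,b_c]_{(\pi)}$. To see this, note that each element of
$C/\pi^N$ is a polynomial over $O$ in the $s_i$ and in $p^N$-th powers,
and that such a power depends only on a residue. So the given elements
come from the Cohen subring of a countably generated subfield
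$k_\infty\subset k$ over $\kappa$ with $p$-basis $(s_i)$. Write
$k_\infty$ as an increasing union of finitely generated extensions $k_i$
of $\kappa$. Each $k_i$ has a flat lift to $O/\pi^N$ of the required
form. By formal smoothness, the inclusions lift, and the direct limit is
the unique flat lift of $k_\infty$. The elements come from a finite
stage. Its map to $C/\pi^N$ lifts to $C$, again by formal smoothness.

Start with blocks of the form $(\phi',0,0)$, where the second group is as
long as $\phi'$ and the third has length $e$. Choose $C_0$ over which the
three ideals are defined. Let $\gamma\in C_0$ lift a primitive element of
its residue field over $\kappa(b)$. Write $\gamma\equiv a/h$ modulo
$\fm^N$, with $a\in A$ and $h\in A\setminus\fp$. Replace every block by
$(h\phi',a\phi',0)$. The common factor $h$ only rescales $\tau$. So the
new ideals are transforms of the old ones by an automorphism of
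$P_{C_0}$, and they are still defined over $C_0$.

On their support, the second group of coordinates is $\gamma$ times the
first. Hence their other Galois conjugates over $C_b$ are unit ideals
along $\phi(W_{[1]})$. Let $\fq_0$ be the product of all conjugates of
$\fq^\natural$. It is defined over $C_b$ and contains a power of $\pi$,
so it is defined over $O[b]_{(\pi)}$. Extend it to
$\overline P\times\bP^c$ by taking the schematic closure. Let $T$ be the
blow-up of the product of the three ideals $\fq_0$.

Now (1) is clear. In (2), the pull-back of $\fq_0$ agrees with
$\fq\cO_E$ modulo $\fm^N$. By Nakayama's lemma it equals this invertible
ideal, so the morphism lifts. The coordinates of the lift are ratios.
This proves (2), and Step 1 gives (3).
\end{proof}

\section{Semistable alterations}\label{proof}

We now prove Main Theorem~\ref{MT1}.

\begin{proof}\leavevmode

\noindent
{\bf Step 1.} We make some reductions.

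\smallskip\noindent
{\bf (1-1)} By Chow's lemma and passage to a projective closure, we may
assume that $X$ is projective over $A$. Replace $A$ by the normalization
of its image in $\Gamma(X,\cO_X)$, and $X$ by its strict transform. A
normal quasi-excellent domain is excellent (see \cite[\S5, (1-4)]{KS}).

By (T1), the generic fiber of any integral projective $A$-scheme flat
over $O$ can be resolved by a blow-up that does not change the regular
locus. So it suffices to find a marked projective alteration that is
semistable along its special fiber. We may assume that $\pi$ is not a
unit in $A$.

\smallskip\noindent
{\bf (1-2)} We may assume that $\kappa$ is algebraically closed. Put
$A_1=(1+\pi A)^{-1}A$ and $A_2=A_1\otimes_OO^{\rm sh}$. For a prime $\fq$
of $A_1$, the number of components of $(A_1/\fq)\otimes O'$ is bounded as
$O'$ runs over the unramified extensions. To see this, normalize
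$A_1/\fq$ and count the points over one maximal ideal, using (E). Hence
every prime of $A_2$ is extended from a finite level, and $A_2$ is
Noetherian. It is excellent by \cite[Theorem 5.3]{Gr}, and it satisfies
(E).

A solution over a component of $A_2$ descends to a finite level, and
semistability descends by faithful flatness. Taking a projective closure
over $A$ does not change the special fiber.

\smallskip\noindent
{\bf Step 2.} We set up an induction.

Let $A\supset O$ be an excellent domain satisfying (E), and let $W$ be an
integral marked projective $A$-scheme dominating $\Spec A$. Call
$x\in V(\pi)$ \emph{good} if $W$ is semistable at all points over $x$ and
each $W_J^\circ\to\Spec A/\pi$ is Sard at $x$. Otherwise call $x$
\emph{bad}.

The non-semistable locus of $W_\kappa$ is closed, and the sets
\eqref{Lambda} are constructible. Considering their generic points, we
see that every bad point is a specialization of one of finitely many bad
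points. Let $r$ be the largest value of $\delta$ at a bad point, and let
$z,z_1,\dots,z_q$ be the bad points where it is attained.

\begin{claim}\label{key}
There are an extension $O'$ of $O$, an $O'$-domain $A'$ finite over $A$
and containing it, and a projective alteration $W'\to W$, with $W'$ an
$A'$-scheme marked over $O'$, such that the following hold. Each $z_i$
has exactly one preimage in $\Spec A'$, and all other bad points of $W'$
have $\delta<r$.
\end{claim}

Start with $W=X$, marked by the single divisor $X_\kappa$. The claim
lowers $(r,q)$ lexicographically, so it implies the theorem. The rest of
the proof establishes the claim.

Let $U\subset V(\pi)$ be the complement of the closure of the bad points.
It contains all points with $\delta\ge r$ other than $z$ and the $z_i$.
By (1-1), we may assume that $W[1/p]$ is regular, so (A1) holds.

Choose lifts $s_1,\dots,s_r\in A$ of a $p$-basis of $k(z)$. Add to them
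general combinations of elements of $\fp$ whose first jets span along
$U$. Such elements exist in any ideal with no zero on $U$: multiply its
generators by $1$ and by functions whose differentials generate
$\Omega_{A/\pi}$. Here and below, general constants are lifted from
$\kappa$ to $O$. By Theorem~\ref{Bertini}(3), the $ds_i$ are independent
on each $W_J^\circ$ over all points of $U$ with $\delta\ge r$. Thus (A2)
holds.

We use the notation of \S\ref{tube}. Apply Theorem~\ref{tubular} with
$e>\nu+\max_{x\in V(\pi)}D(x)$. Then apply Theorem~\ref{algebraic} to
$T\to\bP^c$, obtaining $\tB$ and $\rho$.

\smallskip\noindent
{\bf Step 3.} We lift $b$ to $\tB$ over a finite extension of $A$.

\smallskip\noindent
{\bf (3-1)} Restrict $\rho$ to the hyperplane of $\tB$ where the first
coordinate is $1$. By homogeneity, the resulting rational map to $\bP^c$
is dominant and generically finite on special fibers. So $b$ lifts to a
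point $\beta\in\tB(C')$, where $C'$ is the normalization of $C$ in a
finite Galois extension. The reduction of $\beta$ is the generic point of
that hyperplane in $\tB_\kappa$.

By (T2) and Lemma~\ref{fields}, we can choose an extension $O'$, with
uniformizer $\pi'$, and enlarge $C'$ accordingly, so that $\pi'$ is a
uniformizer of $C'$. We may assume that $B'$ and $Y$ exist over $O'$.

By Theorem~\ref{algebraic} and Lemma~\ref{test}(1), the generic point of
$\tB_\kappa$ has an open neighborhood $B^\circ\subset\tB$ over which
$\rho\ne0$, $B'$ is finite \'etale, $Y$ is flat, and each
$Y_K\to\tB_\kappa$ is smooth of relative dimension $m+1-|K|$. Scaling
$\beta$ by a unit, for the weighted action, does not change its image
$b$. After any such scaling, a further scaling by a general constant puts
$\beta$ in $B^\circ$.

\smallskip\noindent
{\bf (3-2)} Modulo $\fm^N$, elements of $C$ are fractions with
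denominator $h\in A\setminus\fp$. A high $p$-power of $h$ is congruent to
a unit of $C$. So we can clear denominators using units of $C$. We may
take $h$ to vanish at all the $z_i$.

The Galois extension $C\otimes_OO'\subset C'$ has ramification index one,
so its inertia group is a $p$-group. It is therefore a tower of monogenic
extensions: an unramified one, followed by extensions of degree $p$. We
imitate this tower over $A\otimes_OO'$, one step at a time.

At each step, scale the generator $y$ as above. Its minimal polynomial,
of degree at least two, is then congruent modulo $\fm^N$ to a monic
polynomial over the ring already constructed, whose lower coefficients
vanish over the $z_i$. Let $\fc$ be the product of $\fp^N$ and the primes
of the $z_i$. Add to this polynomial a general combination of
polynomials, of degree at most one and with coefficients in the ideal
generated by $\fc$, whose first jets span over $U$. Then adjoin a root.

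We obtain a finite flat $A\otimes_OO'$-algebra $A'$, with one point over
each $z_i$ and one point $z'$ over $z$, such that
\begin{equation}\label{cover}
A'\otimes_AR/\fm^N=C'\otimes_CR/\fm^N .
\end{equation}
Put $S=\Spec A'/\pi'$ and $W_J^\flat=W_J^\circ\times_{\Spec A}S$. At each
step, apply Theorem~\ref{Bertini} to the products of the strata and of
the base with $\bA^1$. It shows that, over $U$, the scheme $W_J^\flat$ is
regular and Sard over $S$, and that its sheaf of differentials has the
same rank as that of $W_J^\circ$.

\smallskip\noindent
{\bf (3-3)} After scaling, $\beta$ lies in $B^\circ$ and is congruent
modulo $\fm^N$ to some $\beta'\in\tB(A')$. Add to the coordinates of
$\beta'$ general combinations of elements of $\fp^NA'$ whose first jets
span over $U$. The morphisms $Y_K^\circ\to\tB_\kappa$ are Sard by
Lemma~\ref{test}(1). By Theorem~\ref{Bertini}, over $x\in U$ the scheme
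\begin{equation}\label{product}
W_J^\flat\times_{\tB}Y_K^\circ
\end{equation}
is regular and Sard over $S$. Its sheaf of differentials has rank
\[
(D(x)+\nu-|J|)+(m+1-|K|).
\]

\smallskip\noindent
{\bf Step 4.} We pull back $Y$ to the tubular neighborhood.

Put $W_1=(\tW\otimes_AA')\times_{\tB}B'$, using $\beta'$. It is
projective over $A$, and near the fiber over $z$ it is finite \'etale
over $\tW\otimes_AA'$. Choose an ample bundle $\mathcal A$ on $B'$, with
a section $\theta$ that vanishes at no point over $\beta'(z')$. The
bundles $\cL_i=(L_i\otimes\fb\cO_{\tW})\otimes\mathcal A$ are ample on
$W_1$.

Let $E\to W_1$ be the total space of $\bigoplus_i\cL_i^{n+1}$, with
tautological sections $\tau_0,\dots,\tau_m$. The sections
$\theta\phi+\tau$ define a morphism to $P$ wherever no block vanishes.
Let $E^\circ$ be the open set where this morphism is defined and the
image in $P\times\bP^c$ misses the center of $T$. Near the fiber over
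$z$, division by $\theta$ identifies $E$ with a flat $E^0$-scheme. Hence
$E$ maps to $T\times_{\bP^c}B'$ on $E^\circ$, and also near the fiber
over $z$ by Theorem~\ref{tubular}(2).

Let $V\subset E\times_{B'}Y$ be the reduced closure of the fiber of
$E^\circ\times_{\overline P\times B'}Y$ over the generic point of
$\Spec A$. It is projective over $E$. Every generic point of $\Spec A'$
specializes to $z'$, so it maps into $B^\circ$. Moreover, in
characteristic $0$ the fibers of $E^\circ\to W_1$ are smooth of relative
dimension one over $P$. Thus $V$ is nonempty, and its components have
relative dimension $\nu+m+1$ over $A$. Mark $V$ by pull-back from $Y$,
and let $V\to G\to E$ be the Stein factorization.

\begin{claim}\label{overU}
At points lying over both $U$ and $E^\circ$, the scheme $V$ is
semistable. This part of $V_K^\circ$ is Sard over $S$ and over
$G_\kappa$.
\end{claim}

The scheme $Y_K^\circ$, restricted over $P$, maps to a single
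$P_J^\circ$. Over $U$ we have $\fb=\cO_W$, so $\theta\phi+\tau$ ranges
over all tuples of sections. Hence the part of $E^\circ$ above
$W_J^\flat$ is smooth over $(W_J^\flat\times_{\tB}B')\times P_J^\circ$.
It is open in a torsor under a torus of dimension $|J|$, which records
the scalings of the blocks that preserve the nonzero $d_i$.

Consequently, the preimage of $Y_K^\circ$ in
$E^\circ\times_{\overline P\times B'}Y$ is smooth of relative dimension
$|J|$ over \eqref{product}. Its sheaf of differentials has rank
$D(x)+(\nu+m+1)-|K|$. As in \eqref{criterion}, the embedding dimension of
this fiber product at a point of $V$ is then at most the dimension of $V$
there. So the two schemes agree near that point and are semistable. The
Sard property over $S$ is inherited from \eqref{product}. By
Theorem~\ref{algebraic}(3), base change and \eqref{qf}, this part of
$V_K^\circ$ is smoothly covered over $G$. Claim~\ref{overU} follows.

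Let $k'$ be the residue field of $C'$. By clearing denominators, choose
$s'_1,\dots,s'_r\in A'$ that are congruent modulo $\fm^N$ to elements of
$C'$ lifting a $p$-basis of $k'$.

\begin{claim}\label{overz}
At points over $z$, the scheme $V$ is semistable, the $ds'_i$ are
independent on each $V_K$, and $V_K\to G_\kappa$ is Sard.
\end{claim}

Let $v\in V_K$ lie over $z$, with images $y\in Y$, $g\in G$ and
$\epsilon\in E$. Near $v$, the morphisms $V\to E\to T$ and $V\to Y\to T$
agree, since they agree generically. By \eqref{cover}, $(V_K)_{[2]}$ maps
to the smooth $k'$-scheme $Y_{K,k'}=Y_K\times_{\tB}\Spec k'$. Reduction
modulo $\fm^2$ does not change $\Omega_{V_K}(v)$.

The scheme $E_{[2]}$ is \'etale over $E^0_{[2]}\otimes_CC'$. By
Theorem~\ref{tubular}(3), the space $\Omega_{V_K}(v)$ is therefore
spanned by $\Omega_{Y_{K,k'}}(y)$ and by $d+1$ differentials from $E$
that depend only on $\epsilon$. Its dimension is at most
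\[
r+(m+1-|K|)+(d+1)=D(z)+(\nu+m+1)-|K| .
\]
By \eqref{criterion}, $V$ is semistable at $v$. Equality then holds for
every $K$ with $v\in V_K$, so there is no relation among these
generators. In particular, the $ds'_i$ are independent.

Near $g$, the scheme $G$ maps to $T'$. Let $t'$ be the image of $g$ in
$T'\times_{\tB}\Spec k'$. By Theorem~\ref{algebraic}(3) and
Lemma~\ref{test}(1), there are $\delta(t')$ differentials at $t'$ that
are independent at all points of $Y_{K,k'}$ above it. Together with the
$d+1$ differentials from $E$, they are independent at all points of $V_K$
over $g$. Theorem~\ref{tubular}(3) also bounds the transcendence degree
of $k(g)/k(t')$ by $d+1$, so $\delta(g)\le\delta(t')+d+1$. Now
Lemma~\ref{test}(2) proves Claim~\ref{overz}.

\smallskip\noindent
{\bf Step 5.} We cut $V$ down to an alteration of $W$.

Say that $\tau_j$ is a section of $\cL_{i(j)}$. This bundle is ample on
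$G$, since $G$ is affine over $W_1$. Choose sections of some power
$\cL_{i(j)}^{a_0}$ on $G$ whose first jets span along $G_\kappa$. For
large $a$, multiply them by generating sections of $\cL_{i(j)}^{a-a_0}$
on $W_1$. The jets of the products $H_{jh}$ still span. Put
\[
F_j=\tau_j^a+\sum_ht_{jh}H_{jh}\qquad(0\le j\le m),
\]
with $t$ general, and let $V'\subset V$ be their zero locus.

Since $G$ is finite over $E$, there is an integer $a_1$, independent of
$a$, such that
\[
|H_{jh}|\le\max(1,|\tau_0|,\dots,|\tau_m|)^{a_1}
\]
for every valuation of a residue field of $G$ having a center on $W_1$.
Take $a>a_1$. Then $|F_j|\le1$ for all $j$ forces $|\tau_j|\le1$ for all
$j$. So $F$ defines a finite morphism from $G$ to a vector bundle of rank
$m+1$ over $W_1$. It follows that $V'$ is projective over $W_1$. The
generic fiber of $G\to W$ has dimension $m+1$, so $V'$ dominates $W$.

The scheme $G$ lies over the closure of the generic fiber of
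$W_1\to\Spec A$. By the dimension formula, the special fiber of this
closure has $\delta<e$. Over $U$, the complement of $E^\circ$ has
codimension at least $e$ in each fiber of $E\to W_1$. Its preimage in
$G_\kappa$ thus has $\delta<m+1$ over $U$, and $V'$ avoids it by
Lemma~\ref{slice}.

Over $U$, Claim~\ref{overU} and Theorem~\ref{Bertini}(1),(2) now show
that $V'$ is semistable and that each ${V'_K}^{\circ}$ is Sard over $S$.

Over $z$, localize $A$ at $\fp$ and apply Theorem~\ref{Bertini} along the
closed fiber, using Claim~\ref{overz}. By (1), $V'$ is semistable there.
Apply (2) with $\sigma=(s'_1,\dots,s'_r)$. The set occurring in (2) has
$\delta\le r$. It is stable under scaling $\xi\ne0$, and it lies over
points with $\delta\ge r$. So it is empty, and the $ds'_i$ remain
independent on $V'_K$. Since $V'_K$ is proper over $S$, it is Sard at
$z'$ by Lemma~\ref{test}(2).

Let $W'$ be a reduced component of $V'$ dominating $W$. It agrees with
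$V'$ near each of its points over $U\cup\{z\}$. By properness it has a
point over $z$, where it is cut out of $V$ by $m+1$ regular parameters.
The dimension formula shows that its relative dimension over $A$ is
$\nu$. Hence $W'\to W$ is a projective alteration. Replace $A'$ by its
image in $\Gamma(W',\cO_{W'})$. All points over $U\cup\{z\}$ are good.
This proves Claim~\ref{key}, and with it Main Theorem~\ref{MT1}.
\end{proof}

\appendix
\section{The lifting property}\label{app}

Let $\mathbf P$ be the property of being a quasi-excellent $O$-algebra
satisfying (E). By Lemma~\ref{fields}, it is preserved by extensions of
finite type and by localizations.

Suppose that $A$ is Noetherian and $I$-adically complete, and that $A/I$
has $\mathbf P$. Then $A$ is quasi-excellent, by the theorem of
Nishimura--Nishimura and Gabber \cite[Main Theorem 1]{KS}. Every maximal
ideal of $A$ contains $I$, so $A$ satisfies (E). Thus $\mathbf P$ has the
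lifting property in the sense of \cite[Appendix A]{KS}. In particular, it
is preserved by ideal-adic completions. Main Theorem~\ref{MT2} now
follows from Main Theorem~\ref{MT1}.

\end{document}
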